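\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[bookmarks=true]{hyperref}
\hypersetup{colorlinks,citecolor=blue,linkcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\Q{\mathbb{Q}}
\newcommand\area{{\rm area}}
\newcommand\sys{{\rm sys}}
\newcommand\sysg{{\rm sysg}}
\newcommand\rk{{\rm rk}}
\newcommand\vol{{\rm vol}}
\newcommand\Nfr{\mathcal{N}_{fr}}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title{On systoles and free subgroups in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Belolipetsky proved that a surface subgroup of the fundamental group of a closed hyperbolic $3$-manifold $M$ with large systole has genus at least $\exp((\frac12-\epsilon)\sys_1(M))$. We prove that \emph{every} non-free subgroup needs at least $c\exp(\frac12\sys_1(M))$ generators, where $c>0$ is an absolute constant and $M$ is any closed manifold of curvature $\le-1$. More generally, if a group acts on a $\delta$-hyperbolic space and its non-trivial elements have translation length at least $s$, then all its subgroups with at most $c\,2^{s/(2\delta)}$ generators are free. This proves a conjecture of M.~Gromov in full.
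\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed hyperbolic manifold and let $\sys_1(M)$ be the length of its shortest closed geodesic. When the systole is large, $M$ looks like hyperbolic space on a large scale, and one expects that a few loops in $M$ cannot satisfy an essential relation. For the relation that defines a surface group this was made precise by Belolipetsky. Denote by $\sysg(M)$ the least genus of a surface subgroup of $\pi_1(M)$. By \cite[Theorems~2.1 and~5.1]{Bel}, for each $\epsilon>0$ we have
\begin{equation}\label{eq:bel}
\sysg(M)\ge e^{(\frac12-\epsilon)\sys_1(M)}
\end{equation}
once the systole is large enough. The proof compares two estimates for the area of a minimal or harmonic surface. A general subgroup comes with no such surface.

A group is \emph{$k$-free} if any $k$ of its elements generate a free group. Let $\Nfr(M)$ be the largest $k$ for which $\pi_1(M)$ is $k$-free. Gromov asserted in \cite[5.3.A]{Gr1}, in the general setting of hyperbolic groups, that this number grows exponentially with the systole $s$. He later explained that his argument yields only the order $s/\log s$, and he posed the exponential bound as a conjecture \cite[Section~2.4]{Gr2}. Other freeness theorems of this kind are due to Delzant \cite{Del} for two generators, and to Arzhantseva \cite{Arzh} and Kapovich--Weidmann \cite{KW} in general. More recently, Avramidi and Delzant \cite{AD} showed that a $k$-generated group acting on a $\delta$-hyperbolic space is free if its minimal displacement exceeds $100\,\delta\log_2((k+1)!)$. This again gives the order $s/\log s$, which is the best general bound that we know of, even for closed hyperbolic $3$-manifolds. Exponential bounds were obtained for certain towers of $3$-manifolds with large homology, by Belolipetsky \cite[Section~4]{Bel} and by Belolipetsky--D\'oria \cite{BD}.

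Our main result is Theorem~\ref{thm:main}. It implies that a $k$-generated group acting on a $\delta$-hyperbolic space is free whenever its non-trivial elements have translation length at least
$$\delta\,(2\log_2k+C),$$
with an absolute constant $C$. This is Gromov's conjecture (Corollary~\ref{cor:gromov}). For every closed manifold $M$ of curvature $\le-1$, in any dimension, it gives
\begin{equation}\label{eq:intro}
\Nfr(M)\ge c\,e^{\frac12\sys_1(M)}
\end{equation}
with an absolute constant $c>0$ (Corollary~\ref{cor:mfd}).

A surface group of genus $g$ has $2g$ generators and is not free, so \eqref{eq:intro} implies \eqref{eq:bel} and replaces the loss in the exponent by a constant factor. For surfaces in $3$-manifolds alone, the latter improvement also follows by comparing the area of a minimal surface with the area of an embedded disc. The point of \eqref{eq:intro} is that it applies to all non-free subgroups. In particular it applies to $\pi_1(M)$ itself, whose rank is thus exponentially large in the systole. Previously a bound of this order was known for the Heegaard genus, by Bachman--Cooper--White \cite{BCW}.

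The proof is a continuity argument. We pull back the metric to the free group of rank $k$ and join it to a tree metric by a path of invariant metrics, all with the same hyperbolicity constant. Along the path we keep track of two conditions: no non-trivial element is short, and the Poincar\'e series converges at the exponent $1$. When $k$ is much smaller than $e^{s/2}$, these conditions imply stronger versions of themselves, and so they persist to the end of the path. The reason is an estimate, proved with von Neumann dimension, which says that an orbit with convergent Poincar\'e series leaves a ball of radius almost $s/2$ in only $O(k)$ directions. Convergence conditions of this type are known to be related to freeness and convex cocompactness; see Liu--Wang \cite{LW}. In our setting the convergence has to be proved.

In Section~\ref{sec:free} we deduce the theorem and its corollaries from two propositions. The first is proved in Section~\ref{sec:deform}, and the second in Sections~\ref{sec:directions} and~\ref{sec:short}. Section~\ref{sec:congruence} treats congruence covers. We do not know whether the exponent $\frac12$ in \eqref{eq:intro} is optimal. A larger one would improve the classical area bound for the systole of hyperbolic surfaces, as we discuss in Section~\ref{sec:questions}.

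\medskip

\noindent\textsc{Notation.} The letters $C$ and $c$ stand for positive absolute constants, which may change from one occurrence to the next. All actions are isometric. The Gromov product is $(x|y)_w=\frac12(d(x,w)+d(y,w)-d(x,y))$.

\section{Free subgroups}\label{sec:free}

A metric or pseudometric space is \emph{$\delta$-hyperbolic} if any four of its points satisfy
\begin{equation}\label{eq:hyp}
(x|y)_w\ge\min\{(x|z)_w,(z|y)_w\}-\delta
\end{equation}
or, equivalently,
\begin{equation}\label{eq:four}
d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\,d(x,w)+d(y,z)\}+2\delta .
\end{equation}
The space is not assumed to be proper or geodesic. The \emph{translation length} of an isometry $g$ is
$$\ell(g)=\lim_{n\to\infty}\frac{d(x,g^nx)}n=\inf_{n\ge1}\frac{d(x,g^nx)}n ;$$
it does not depend on $x$.

Let $F$ be the free group of rank $k\ge1$ with a fixed basis, and let $|g|$ be the word length. An element of $F$ is \emph{primitive} if it belongs to some basis. As in \cite{KW}, we only need an assumption on the primitive elements.

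\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $F$ act on a $\delta$-hyperbolic space $X$, where $\delta>0$, and let
$$s\ge\delta\,(2\log_2k+C).$$
If $\ell(g)\ge s$ for every primitive $g\in F$, then $\ell(g)\ge s$ for every $g\ne1$. In particular, the action is faithful. Moreover, the orbit maps $F\to X$ are quasi-isometric embeddings.
\end{theorem}

After rescaling the metric we may assume that
$$\delta=\log2,$$
and we do so in all the proofs. Then $4\delta<3$, and the assumption on $s$ takes the form $s\ge2\log k+C$.

The first ingredient of the proof is a deformation. Fix $x_0\in X$ and put $d_\infty(u,v)=d(ux_0,vx_0)$ for $u,v\in F$. For $A\in[0,\infty)$ let $d_A(u,u)=0$, and for $u\ne v$ let
\begin{equation}\label{eq:dA}
d_A(u,v)=\max\Big\{\sum_{i=1}^m d_\infty(u_{i-1},u_i)-(m-1)A\Big\}.
\end{equation}
The maximum is over all $m\ge1$ and all sequences $u=u_0,u_1,\dots,u_m=v$ of distinct vertices which lie in this order on the segment from $u$ to $v$ in the Cayley tree of $F$. Expression \eqref{eq:dA} is a variant of the truncated variation of a path, used in probability theory \cite{Lo}.

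\begin{prop}\label{prop:deform}
For every $A\ge0$, the function $d_A$ is a left-invariant $\delta$-hyperbolic pseudometric on $F$.
\end{prop}

The second ingredient is the following self-improvement property.

\begin{prop}\label{prop:improve}
There is an absolute constant $C_1$ with the following property. Let $F$ act on a $(\log2)$-hyperbolic pseudometric space $Y$, let $o\in Y$, and let $\sigma\ge2\log k+C_1$. Assume that
\begin{equation}\label{eq:weak}
\ell(g)\ge\sigma\ \text{ for all }g\ne1,\qquad\text{and}\qquad\sum_{g\in F}e^{-d(o,go)}<\infty .
\end{equation}
Then:
\begin{itemize}
\item[(a)] $\#\{g\in F\mid d(o,go)<t\}\le e^{\sigma+(1-1/\sigma)t}$ for all $t>0$;
\item[(b)] there is $b>0$ such that $d(o,go)\ge b|g|$ for all $g\in F$;
\item[(c)] every $g\ne1$ with $\ell(g)\le\sigma+1$ is primitive.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\sigma=s-1$. We choose $C$ so that $\sigma\ge2\log k+C_1$ and $e^s>2k$. We will apply Proposition~\ref{prop:improve} to the spaces $Y=(F,d_A)$ with $o=1$, which is allowed by Proposition~\ref{prop:deform}. Let $\ell_A$ be the translation length for $d_A$. By \eqref{eq:dA},
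\begin{equation}\label{eq:cont}
d_A\ge d_\infty\qquad\text{and}\qquad|d_A(1,g)-d_{A'}(1,g)|\le|A-A'|\,|g|.
\end{equation}
Moreover, for each $g$ we have $d_A(1,g)=d_\infty(1,g)$ when $A$ is large.

Call $A\in[0,\infty]$ \emph{good} if $d_A$ satisfies the inequality in (a) and $\ell_A(g)\ge s$ for all $g\ne1$. The second condition means that $d_A(1,g^n)\ge ns$ for all $g\ne1$ and $n\ge1$. Both conditions pass to pointwise limits, so the good parameters form a closed subset of $[0,\infty]$.

If $A$ is good, then $d_A$ satisfies \eqref{eq:weak}. The converse also holds. Indeed, \eqref{eq:weak} gives (a), and an element $g\ne1$ with $\ell_A(g)<s$ would be primitive by (c). This is impossible, because primitive elements satisfy $\ell_A(g)\ge\ell(g)\ge s$.

The elements of the basis are primitive, so $d_0(1,g)\ge s|g|$. As $e^s>2k$, the metric $d_0$ satisfies \eqref{eq:weak}. Hence $0$ is good.

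Now let $A<\infty$ be good. By (b) and \eqref{eq:cont}, for all $A'$ close to $A$ we have $d_{A'}\ge(1-\frac1{2s})d_A$. Therefore $\ell_{A'}(g)\ge s-\frac12$ for $g\ne1$. The series in \eqref{eq:weak} converges for $d_{A'}$, by (a) for $d_A$ and because $1-\frac1{2s}>1-\frac1\sigma$. Hence $A'$ is good.

By connectedness every finite $A$ is good, and then so is $A=\infty$. This gives $\ell(g)\ge s$ for all $g\ne1$. Finally, (b) for $d_\infty$ shows that the orbit map is a quasi-isometric embedding.
\end{proof}

We can now deduce Gromov's conjecture.

\begin{cor}\label{cor:gromov}
There is an absolute constant $c>0$ with the following property. Let a group $\Gamma$ act on a $\delta$-hyperbolic space $X$, $\delta>0$, with $\ell(\gamma)\ge s$ for all $\gamma\ne1$. Then every subgroup of $\Gamma$ generated by at most $c\,2^{s/(2\delta)}$ elements is free, and its orbit maps are quasi-isometric embeddings. If $X$ is geodesic, it suffices to assume that $d(x,\gamma x)\ge s$ for all $x\in X$ and $\gamma\ne1$.
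\end{cor}

\begin{proof}
Let $\Delta\ne1$ be such a subgroup, let $k$ be its minimal number of generators, and choose an epimorphism $F\to\Delta$. By minimality of $k$, the kernel contains no primitive element. If $c\le2^{-C/2}$, Theorem~\ref{thm:main} applies to the resulting action of $F$. It shows that the kernel is trivial and gives the claim about orbit maps.

For the last assertion take $\delta=\log2$ and decrease $c$. There is nothing to prove unless $s\ge10$, and in that case Lemma~\ref{lem:axis} below gives $\ell(\gamma)\ge s-6$ for all $\gamma\ne1$.
\end{proof}

Let $\rk(M)$ denote the minimal number of generators of $\pi_1(M)$.

\begin{cor}\label{cor:mfd}
There is an absolute constant $c>0$ such that every closed Riemannian manifold $M$ of dimension at least $2$ and sectional curvature $\le-1$ satisfies
$$\min\{2\,\sysg(M),\,\rk(M)\}>\Nfr(M)\ge c\,e^{\frac12\sys_1(M)}.$$
\end{cor}

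\begin{proof}
The first inequality holds because surface groups and $\pi_1(M)$ are not free. The universal cover of $M$ is a CAT$(-1)$ space. By a theorem of Nica and \v{S}pakula \cite[Theorem~5.1]{NS}, such spaces satisfy
$$e^{-(x|y)_w}\le e^{-(x|z)_w}+e^{-(z|y)_w},$$
so they are $(\log2)$-hyperbolic. We apply Corollary~\ref{cor:gromov} with $s=\sys_1(M)$. Since $\pi_1(M)$ is torsion-free, $\Nfr(M)\ge1$, and so rounding down to an integer costs at most a factor $2$ in $c$.
\end{proof}

\section{Deformation of the metric}\label{sec:deform}

We introduce the subdivision points in \eqref{eq:dA} one at a time. It is essential that a single step causes no loss at all in $\delta$.

\begin{lemma}\label{lem:step}
Let $(V,d)$ be a $\delta$-hyperbolic pseudometric space with an equivalence relation $\sim$, let $p\in V$, and let $A\ge0$. Put $d'(x,y)=d(x,y)$ if $x\sim y$, and
$$d'(x,y)=\max\{d(x,y),\ d(x,p)+d(p,y)-A\}\quad\text{if }x\not\sim y.$$
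Then $d'$ is a $\delta$-hyperbolic pseudometric.
\end{lemma}

\begin{proof}
The inequality $d'(x,y)\le d'(x,z)+d'(z,y)$ is clear if $d'(x,y)=d(x,y)$. Otherwise $x\not\sim y$, and by symmetry we may assume $z\not\sim y$. Then
$$d'(x,z)+d'(z,y)\ge d(x,z)+d(z,p)+d(p,y)-A\ge d'(x,y).$$

Put $K=e^\delta$, $\lambda=e^{-A/2}$ and $r(x,y)=e^{-(x|y)_p}$. Let $r'(x,y)=r(x,y)$ if $x\sim y$, and $r'(x,y)=\max\{r(x,y),\lambda\}$ otherwise. Then
$$d'(x,y)=d(x,p)+d(y,p)+2\log r'(x,y),$$
so condition \eqref{eq:four} for $d'$ reads
\begin{equation}\label{eq:mult}
r'(x,y)\,r'(z,w)\le K\max\{r'(x,z)\,r'(y,w),\ r'(x,w)\,r'(y,z)\}.
\end{equation}
We know that \eqref{eq:mult} holds for $r$. We also have
\begin{equation}\label{eq:three}
r'(x,y)\le K\max\{r'(x,v),r'(v,y)\}\quad\text{for all }v\in V.
\end{equation}
Indeed, this holds for $r$ by \eqref{eq:hyp}, and if $x\not\sim y$, then $v$ is inequivalent to $x$ or to $y$.

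Suppose that \eqref{eq:mult} fails. Since $r'\ge r$, one of the factors on the left differs from the corresponding value of $r$. So we may assume that $z\not\sim w$ and $r'(z,w)=\lambda$. With $a=r'(x,y)/K$ we get
$$r'(x,z)\,r'(y,w)<a\lambda,\qquad r'(x,w)\,r'(y,z)<a\lambda .$$
By \eqref{eq:three}, after exchanging $x$ and $y$ if necessary, $r'(x,z)\ge a$. Hence $r'(y,w)<\lambda$, which forces $y\sim w$. Then $y\not\sim z$, so $r'(y,z)\ge\lambda$ and $r'(x,w)<a$. Now \eqref{eq:three} gives $r'(y,w)\ge a$. Hence $r'(x,z)<\lambda$, which forces $x\sim z$ and $x\not\sim w$. We arrive at the contradiction
$$\lambda\le r'(x,w)<a\le r'(x,z)<\lambda .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deform}]
Left-invariance is clear. For a finite set $P\subset F$ define $d^P$ by \eqref{eq:dA}, with the restriction that $u_1,\dots,u_{m-1}\in P$. Thus $d^\emptyset=d_\infty$. Let $p\notin P$. If $p$ is an interior vertex of the segment from $u$ to $v$, then
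$$d^{P\cup\{p\}}(u,v)=\max\{d^P(u,v),\ d^P(u,p)+d^P(p,v)-A\},$$
and otherwise $d^{P\cup\{p\}}(u,v)=d^P(u,v)$. This is the operation of Lemma~\ref{lem:step}, where the equivalence classes are $\{p\}$ and the branches of the Cayley tree at $p$. By induction every $d^P$ is a $\delta$-hyperbolic pseudometric. On any four given points $d_A$ coincides with $d^P$ for a suitable $P$.
\end{proof}

\section{Directions in an orbit}\label{sec:directions}

In this section $Y$ is a geodesic $(\log2)$-hyperbolic metric space. We first recall some standard facts. Directly from the definition,
$$(x|y)_w+(w|y)_x=d(x,w)\qquad\text{and}\qquad|(x|y)_w-(x|y)_{w'}|\le d(w,w').$$

Next, Frink's chain inequality \cite{Fr} says that for any points $w,x_0,\dots,x_n$, $n\ge1$,
\begin{equation}\label{eq:frink}
e^{-(x_0|x_n)_w}\le4\sum_{i=1}^ne^{-(x_{i-1}|x_i)_w}.
\end{equation}
This is where the value $\delta=\log2$ matters, so we recall the argument. Write $r(x,y)=e^{-(x|y)_w}$, $r_i=r(x_{i-1},x_i)$ and $D=r(x_0,x_n)$. One shows by induction on $n\ge2$ that $D\le2r_1+4(r_2+\dots+r_{n-1})+2r_n$. Let $i<n$ be maximal with $D\le2r(x_i,x_n)$. If $i=n-1$, we are done. Otherwise $D\le2r(x_0,x_{i+1})$ by \eqref{eq:hyp}, which settles the case $i=0$. In the remaining cases we apply the inductive hypothesis to both terms of $D\le r(x_0,x_{i+1})+r(x_i,x_n)$.

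Finally, let $\gamma:[0,L]\to Y$ be a geodesic from $a$ to $b$. We give a point $z\in Y$ the \emph{coordinates} $\tau(z)=(z|b)_a\in[0,L]$ and $h(z)=(a|b)_z$. The numbers $(z|a)_{\gamma(t)}$ and $(z|b)_{\gamma(t)}$ have difference $t-\tau(z)$ and sum $d(z,\gamma(t))-h(z)$. By \eqref{eq:hyp} the smaller one lies in $[0,\delta]$. Therefore
\begin{gather}
(z|a)_{\gamma(t)}\ge t-\tau(z),\qquad(z|b)_{\gamma(t)}\ge\tau(z)-t,\label{eq:tau}\\
0\le d(z,\gamma(t))-h(z)-|\tau(z)-t|\le2\delta.\label{eq:coord}
\end{gather}

\begin{prop}\label{prop:count}
There is an absolute constant $C_0$ with the following property. Let a group $G$ generated by $k\ge1$ elements act on $Y$, let $o\in Y$, and let $\sigma\ge2000$. Assume that $d(o,go)\ge\sigma$ for all $g\ne1$ and that $\sum_{g\in G}e^{-d(o,go)}<\infty$. If the points $z_1,\dots,z_n\in Go\setminus\{o\}$ satisfy
$$(z_i|z_j)_o\le\sigma/2-500\quad\text{for }i\ne j,$$
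then $n\le C_0k$.
\end{prop}

For a Fuchsian group this reflects the fact that the area of the convex core is $O(k)$. In general we will find on almost every geodesic $[o,z_j]$ a point from which a definite part of the orbit is seen in each of two separated directions. Each such point gives an $l^2$-cocycle, and these cocycles are sufficiently independent. We measure subsets of the orbit as in the constructions of Patterson \cite{Pat} and Sullivan \cite{Sul}. The passage from Lipschitz functions in a visual metric to cocycles is familiar from $l^p$-cohomology; see Bourdon--Pajot \cite{BP}.

\begin{proof}
Let $Z=Go$. Since the series converges, bounded subsets of $Z$ are finite. For $y\in Y$ define a probability measure $\nu_y$ on $Z$ by
$$\nu_y(z)=\frac{e^{-d(y,z)}}{\phi(y)},\qquad\phi(y)=\sum_{z\in Z}e^{-d(y,z)}.$$
The triangle inequality gives
\begin{equation}\label{eq:harnack}
\nu_y\le e^{2d(y,y')}\nu_{y'}.
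\end{equation}

\smallskip
\noindent\emph{Step 1. Choice of geodesics.}
Given $z\in Z\setminus\{o\}$, let $z'$ be a point closest to $o$ in the set
$$E=\{p\in Z\setminus\{o\}\mid(o|z)_p\le\sigma/2-1\},$$
which contains $z$. Then $(z|z')_o=d(o,z')-(o|z)_{z'}>\sigma/2$.

We claim that $(o|z')_p>\sigma/2-2$ for all $p\in Z\setminus\{o,z'\}$. Suppose that this fails for some $p$. As $d(p,z')\ge\sigma$, we get $d(o,p)<d(o,z')$ and $(o|p)_{z'}>\sigma/2$. Since $z'\in E$, inequality \eqref{eq:hyp} at $z'$ gives $(p|z)_{z'}<\sigma/2$, and so $(z|z')_p>\sigma/2$. Now \eqref{eq:hyp} at $p$ gives $(o|z)_p\le\sigma/2-2+\delta$. Thus $p\in E$, contrary to the choice of $z'$.

We replace each $z_j$ by $z_j'$. Using \eqref{eq:hyp} twice, we see that now
\begin{equation}\label{eq:visible}
(z_i|z_j)_o\le\frac\sigma2-498\ \ (i\ne j),\qquad(o|z_j)_p>\frac\sigma2-2\ \ (p\in Z\setminus\{o,z_j\}).
\end{equation}
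Let $\gamma_j$ be a geodesic from $o$ to $z_j$, let $r=\sigma/2-200$, and let $x_j=\gamma_j(r)$. For $\alpha=(g,j)\in G\times\{1,\dots,n\}$ we write $\gamma_\alpha=g\gamma_j$ and $x_\alpha=gx_j$, and we use the same convention for all later objects indexed by $j$.

Points $x_\alpha$ with different indices are at distance at least $400$. For different elements $g$ this holds because $\sigma-2r=400$. For the same $g$ it holds because $(x_i|x_j)_o\le(z_i|z_j)_o+2\delta$. We deduce that
\begin{equation}\label{eq:two}
\text{for each $\alpha$, at most two indices $\beta$ satisfy $d(x_\beta,\gamma_\alpha)\le50$.}
\end{equation}
Indeed, if $\beta=(g,i)$ is such an index, then $d(go,\gamma_\alpha)\le r+50$, so $go$ is an endpoint of $\gamma_\alpha$ by \eqref{eq:visible}. The point $x_\beta$ is then within $100$ of the point of $\gamma_\alpha$ at distance $r$ from this endpoint. Hence each endpoint accounts for at most one $\beta$.

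\smallskip
\noindent\emph{Step 2. Balanced points.}
Let $\epsilon=e^{-100}$. We call $w\in Y$ \emph{balanced} if there are disjoint finite sets $P,Q\subset Z$ such that
$$\nu_w(P)>\epsilon,\qquad\nu_w(Q)>\epsilon,\qquad(p|q)_w\le2\ \text{ for all }p\in P,\ q\in Q.$$
For any $a\in Y$, inequality \eqref{eq:hyp} shows that one of $P$, $Q$ consists entirely of points $z$ with $(z|a)_w\le3$. Hence a balanced point satisfies
\begin{equation}\label{eq:bal}
\nu_w\{z\mid(z|a)_w\le3\}>\epsilon\quad\text{for all }a\in Y.
\end{equation}

Fix $j$, and use the coordinates along $\gamma=\gamma_j:[0,L]\to Y$. Put
$$f_+(t)=\nu_{\gamma(t)}\{\tau\ge t+2\},\qquad f_-(t)=\nu_{\gamma(t)}\{\tau\le t-2\}.$$
If both numbers exceed $\epsilon$, then $\gamma(t)$ is balanced. Indeed, for $\tau(p)\le t-2$ and $\tau(q)\ge t+2$, inequalities \eqref{eq:hyp} and \eqref{eq:tau} give
$$0=(\gamma(0)|\gamma(L))_{\gamma(t)}\ge\min\{2,(p|q)_{\gamma(t)}\}-2\delta,$$
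so $(p|q)_{\gamma(t)}\le2\delta$.

If $f_+(r)$ and $f_-(r)$ both exceed $\epsilon$, we put $w_j=x_j$. Otherwise, reversing $\gamma$ if necessary, we have $x_j=\gamma(t_0)$ with $f_+(t_0)\le\epsilon$. Let $t_i=t_0+4i$, let $m\ge1$ be the first index for which $f_+(t_m)>\epsilon$ or $t_m+4>L$, and put $w_j=\gamma(t_m)$. By \eqref{eq:harnack},
\begin{equation}\label{eq:forward}
\nu_{\gamma(t)}\{\tau\ge t_i+2\}\le e^{2|t-t_i|}\epsilon\quad\text{for }0\le i<m.
\end{equation}
In particular, $f_-(t_m)\ge1-e^8\epsilon>\epsilon$. So in all cases \emph{$w_j$ is either balanced or within distance $4$ of $Z$}.

Let $[w_j,x_j]$ denote the subsegment of $\gamma_j$. We will need the estimate
\begin{equation}\label{eq:back}
\nu_y\{z\mid(z|x_j)_y\le19\}\le e^{-48}\quad\text{for }y\in[w_j,x_j]\text{ with }d(y,x_j)\ge22 .
\end{equation}
To prove it, write $y=\gamma(t)$ and apply \eqref{eq:forward} with $t-26<t_i\le t-22$. This gives $\nu_y\{\tau\ge t-20\}\le e^{-48}$. If $\tau(z)<t-20$, then $(z|\gamma(0))_y>20$ by \eqref{eq:tau}. Since $(\gamma(0)|x_j)_y\ge22$, it follows that $(z|x_j)_y>19$.

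\smallskip
\noindent\emph{Step 3. A set of diameter at most $12$ contains $w_\alpha$ for at most two indices $\alpha$.}
Among the indices in question choose $\alpha$ with $d(w_\alpha,x_\alpha)$ maximal, and let $\beta$ be any of them. By \eqref{eq:two} it suffices to show that $d(x_\beta,\gamma_\alpha)\le50$.

Write $w,x,w',x'$ for $w_\alpha,x_\alpha,w_\beta,x_\beta$. For $0\le t\le d(w',x')$ let $y\in[w,x]$ and $y'\in[w',x']$ be the points at distance $t$ from $w$ and $w'$, respectively. Take the largest $t$ with $d(y,y')\le15$. If $d(y',x')<22$, then $d(x',y)<37$ and we are done.

Otherwise $d(y,y')=15$, and \eqref{eq:back} applies to both $y$ and $y'$. By \eqref{eq:harnack}, and since $e^{-48}(1+e^{30})<1$, there is $z\in Z$ with $(z|x)_y>19$ and $(z|x')_{y'}>19$. Then $(z|x)_{y'}>4$, and so $(x|x')_{y'}>3$. As $(x'|w')_{y'}=0$, we obtain $(x|w')_{y'}\le\delta$. Hence
$$d(y',x)\le d(w',x)-t+2\delta\le d(w,x)+12-t+2\delta .$$
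We also have $d(y',w)\le t+12$. Now \eqref{eq:four} yields
\begin{align*}
d(y,y')+d(w,x)&\le\max\{d(y,w)+d(y',x),\ d(y,x)+d(y',w)\}+2\delta\\
&\le d(w,x)+12+4\delta,
\end{align*}
which contradicts $d(y,y')=15$. This proves the claim of Step~3.

Let $J$ be the set of those $j$ for which $w_j$ is balanced. Every other $w_j$ has a translate in the ball of radius $4$ about $o$. Therefore $|J|\ge n-2$. From now on the indices $\alpha,\beta$ range over $G\times J$.

\smallskip
\noindent\emph{Step 4. Decay along a geodesic.}
Put $H(y,y')=\sum_z\sqrt{\nu_y(z)\nu_{y'}(z)}\le1$. We claim that for all $a,b\in Y$,
\begin{equation}\label{eq:decay}
\sum_{\beta\,:\,(a|b)_{w_\beta}\le3}H(a,w_\beta)\le C.
\end{equation}

Use the coordinates along a geodesic $\gamma$ from $a$ to $b$. By \eqref{eq:coord}, each $w_\beta$ in the sum is within distance $5$ of $\gamma(\tau(w_\beta))$. By Step~3, a closed interval of length $2$ contains $\tau(w_\beta)$ for at most two such $\beta$. So these numbers form a finite sequence $t_1\le t_2\le\cdots$ with $t_{i+2}>t_i+2$.

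Let $\mu_t$ be the probability measure on $Z$ proportional to $e^{-h(z)-|\tau(z)-t|}$. By \eqref{eq:coord} we have $\nu_{\gamma(t)}\le4\mu_t$. Hence $\nu_a\le4\mu_0$, and $\nu_{w_\beta}\le4e^{10}\mu_{t_i}$ for the index $\beta$ corresponding to $t_i$. Put $\eta=\epsilon/(4e^{10})$. Applying \eqref{eq:bal} to both endpoints of $\gamma$ and using \eqref{eq:tau}, we get
\begin{equation}\label{eq:sides}
\mu_{t_i}\{\tau\ge t_i-8\}\ge\eta,\qquad\mu_{t_i}\{\tau\le t_i+8\}\ge\eta .
\end{equation}

Fix an even integer $m>16$ with $e^{-2m}\le\eta^2/2$. Let $t=t_i$ and $t'=t_{i+m}$, so that $t'-t>m$. We divide $Z$ into the sets
$$I_-=\{\tau<t-8\},\quad I_0=\{t-8\le\tau\le t'+8\},\quad I_+=\{\tau>t'+8\}.$$
The ratio $\mu_{t'}/\mu_t$ is a non-decreasing function of $\tau$. It equals a constant $\Lambda$ for $\tau\ge t'$, and it equals $\Lambda e^{-2(t'-t)}$ for $\tau\le t$. Therefore
$$\Lambda\,\mu_t(I_+)\le1,\qquad\eta\le\mu_{t'}(I_-\cup I_0)\le\Lambda\big(\eta^2/2+\mu_t(I_0)\big),$$
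and so $\eta\,\mu_t(I_+)\le\eta^2/2+\mu_t(I_0)$. By \eqref{eq:sides} we also have $\mu_t(I_0)+\mu_t(I_+)\ge\eta$. Together these give $\mu_t(I_0)\ge\eta^2/4$. The ratio $\mu_0/\mu_t$ is a non-increasing function of $\tau$, so
$$\frac{\mu_0(I_+)}{\mu_0(I_0)}\le\frac{\mu_t(I_+)}{\mu_t(I_0)}\le\frac4{\eta^2}.$$
Since $t_{i+2m}-8>t'+8$ whenever $t_{i+2m}$ is defined, we conclude that
$$\mu_0\{\tau\ge t_{i+2m}-8\}\le(1+\eta^2/4)^{-1}\,\mu_0\{\tau\ge t_i-8\}.$$
Iterating, we obtain $\mu_0\{\tau\ge t_l\}\le Ce^{-cl}$ for all $l$.

The only property of the parameter $0$ used here is that it does not exceed the numbers $t_i$ involved. The same argument in the opposite direction, starting from $t_i$, thus gives $\mu_{t_i}\{\tau\le t_l\}\le Ce^{-c(i-l)}$ for $l\le i$. Taking $l=\lceil i/2\rceil$ and using the Cauchy--Schwarz inequality, we find
$$\sum_z\sqrt{\mu_0(z)\mu_{t_i}(z)}\le\mu_0\{\tau\ge t_l\}^{1/2}+\mu_{t_i}\{\tau<t_l\}^{1/2}\le Ce^{-ci}.$$
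Summation over $i$ proves \eqref{eq:decay}.

\smallskip
\noindent\emph{Step 5. Dimension count.}
For $w\in Y$ let $\varrho_w(y,y')$ be the infimum of the sums $\sum_ie^{-(y_{i-1}|y_i)_w}$ over all finite chains from $y$ to $y'$, with $\varrho_w(y,y)=0$. By \eqref{eq:frink} this is a metric on $Y$, and
$$\tfrac14e^{-(y|y')_w}\le\varrho_w(y,y')\le e^{-(y|y')_w}\quad\text{for }y\ne y'.$$
For $j\in J$ choose sets $P_j,Q_j$ which show that $w_j$ is balanced, and put
$$\psi_\beta(y)=\min\{1,\ 30\,\varrho_{w_\beta}(y,Q_\beta)\}.$$
As $4e^2<30$, we have $\psi_\beta=1$ on $P_\beta$ and $\psi_\beta=0$ on $Q_\beta$. Moreover,
\begin{equation}\label{eq:lip}
|\psi_\beta(y)-\psi_\beta(y')|\le30\,e^{-(y|y')_{w_\beta}}.
\end{equation}

For $z,z'\in Z$ consider the vector $v(z,z')=(\psi_\beta(z)-\psi_\beta(z'))_\beta$. Since $(z|z')_{w_\beta}\ge d(w_\beta,z)-d(z,z')$ and the Poincar\'e series converges, this vector lies in $l^1(G\times J)$. We have $v(gz,gz')=g\,v(z,z')$ and $v(z,z')+v(z',z'')=v(z,z'')$. Let $g_1,\dots,g_k$ generate $G$, and let $V\subset l^2(G\times J)$ be the closed $G$-invariant subspace generated by the $k$ vectors $v(g_io,o)$. Then $V$ contains all the vectors $v(z,z')$.

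The space $V$ is the closure of the image of a bounded equivariant operator defined on $l^2(G)^k$. So its von Neumann dimension is at most $k$ (see \cite[Theorem~1.12]{Luck}). If $\Pi$ is the orthogonal projection onto $V$ and $e_\alpha$ is the standard basis, this means that
\begin{equation}\label{eq:dim}
\sum_{j\in J}\norm{\Pi e_{(1,j)}}^2\le k.
\end{equation}

Fix $\alpha$, write $w=w_\alpha$, and define
$$u=\sum_{p\in P_\alpha}\sum_{q\in Q_\alpha}\frac{\nu_w(p)\,\nu_w(q)}{\nu_w(P_\alpha)\,\nu_w(Q_\alpha)}\,v(p,q)\in V.$$
Its coordinate $u_\alpha$ equals $1$, so $\norm{\Pi e_\alpha}\ge1/\norm{u}$. It remains to show that $\norm u\le C$, for then \eqref{eq:dim} gives $n-2\le|J|\le Ck$.

We compare the values of $\psi_\beta$ on $P_\alpha$ and $Q_\alpha$ with $\psi_\beta(w)$. By \eqref{eq:lip},
$$|u_\beta|\le\frac{30}\epsilon\sum_z\nu_w(z)\,e^{-(z|w)_{w_\beta}}=\frac{30}\epsilon\,\theta_\beta^{1/2}H(w,w_\beta),\qquad\theta_\beta=e^{-d(w,w_\beta)}\frac{\phi(w_\beta)}{\phi(w)},$$
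where the equality is obtained by expanding the Gromov product. The triangle inequality gives $\nu_w\ge\theta_\beta\,\nu_{w_\beta}$. Hence, by \eqref{eq:bal},
$$\epsilon\,\theta_\beta\le\nu_w\{z\mid(z|w)_{w_\beta}\le3\}.$$
Using $H^2\le H$, and then \eqref{eq:decay} with $a=w$ and $b=z$, we conclude that
$$\norm u^2\le\frac{900}{\epsilon^3}\sum_z\nu_w(z)\sum_{\beta\,:\,(w|z)_{w_\beta}\le3}H(w,w_\beta)\le C.\qedhere$$
\end{proof}

\section{Growth and short elements}\label{sec:short}

We begin with a standard lemma on almost minimal displacement.

\begin{lemma}\label{lem:axis}
Let $g$ be an isometry of a geodesic $(\log2)$-hyperbolic space with $m=\inf_yd(y,gy)\ge10$. If $d(p,gp)\le m+1$, then $(g^{-1}p|gp)_p<2$ and $d(p,gp)\le\ell(g)+6$.
\end{lemma}

\begin{proof}
Let $D=d(p,gp)$ and let $y$ be a midpoint of $p$ and $gp$. Since $d(y,g^{-1}y)\ge D-1$, two applications of \eqref{eq:hyp} give
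$$\tfrac12\ge(g^{-1}y|y)_p\ge\min\{D/2,\,(g^{-1}p|gp)_p\}-2\delta .$$
This proves the first claim. Put $p_n=g^np$, so that $(p_{n-1}|p_{n+1})_{p_n}<2$ for all $n$. If $(p_0|p_{n+1})_{p_n}<3$, then $(p_0|p_n)_{p_{n+1}}>D-3\ge7$, and \eqref{eq:hyp} gives $(p_0|p_{n+2})_{p_{n+1}}<3$. By induction, $d(p_0,p_{n+1})\ge d(p_0,p_n)+D-6$ for all $n\ge1$. Hence $\ell(g)\ge D-6$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
Every metric space embeds isometrically in its injective hull. The hull is geodesic, isometric actions extend to it, and it satisfies \eqref{eq:four} with the same constant as the original space \cite[Proposition~1.3 and Section~3]{Lang}. After identifying points at distance zero, we may therefore assume that $Y$ is a geodesic metric space. By \eqref{eq:weak}, the action is free and Proposition~\ref{prop:count} applies with any base point. Put
$$R=\sigma/2-502,\qquad N=C_0k+1,$$
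and choose $C_1$ so large that $\sigma\ge2000$ and $N\le e^{R-10}$. We will use two properties, which hold for every point $p\in Y$ and every orbit $Z$ of $F$.

\begin{itemize}
\item[(i)] The orbit $Z$ can be divided into at most $N$ parts so that $(z|z')_p\ge R$ for any distinct $z,z'$ in the same part.
\item[(ii)] If $z_0\ne z_m$ are joined by a chain $z_0,z_1,\dots,z_m$ in $Z$ with $(z_{i-1}|z_i)_p\ge R$ for all $i$, then $(z_0|z_m)_p>7$.
\end{itemize}

To prove (i), choose a maximal family $u_1,\dots,u_n\in Fp\setminus\{p\}$ with pairwise Gromov products at $p$ at most $\sigma/2-500$. By Proposition~\ref{prop:count}, $n\le C_0k$. Every $u\in Fp\setminus\{p\}$ satisfies $(u|u_i)_p>\sigma/2-500$ for some $i$. Let $\pi:Z\to Fp$ be an equivariant map which sends each point to a nearest point of $Fp$. It is a bijection, and we let $\pi^{-1}(p)$ form a part by itself. For any other $z$ we have $d(z,\pi z)\le d(z,p)$, and hence $(z|\pi z)_p\ge\sigma/2$. So $(z|u_i)_p\ge\sigma/2-500-\delta$ for some $i$. We group the points according to $i$ and apply \eqref{eq:hyp}.

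To prove (ii), take a shortest such chain with the given ends. It meets each part from (i) at most twice, so $m\le2N$. Now \eqref{eq:frink} gives $e^{-(z_0|z_m)_p}\le8Ne^{-R}<e^{-7}$.

\smallskip
(a) We show by induction on $n\ge1$ that $Fo$ can be divided into at most $N^n$ parts so that $(z|z')_o\ge n(R-2)$ for distinct $z,z'$ in the same part. For $n=1$ this follows from (i). Let $S$ be a part at stage $n$ with at least two points, and let $p$ be the point at distance $n(R-2)$ from $o$ on a geodesic to some point of $S$. For $z\in S$, inequality \eqref{eq:hyp} gives $(z|p)_o\ge d(o,p)-\delta$, that is, $(o|z)_p\le\delta$. We subdivide $S$ using (i) at $p$. Distinct points of a new part satisfy
$$(z|z')_o=d(o,p)+(z|z')_p-(o|z)_p-(o|z')_p\ge(n+1)(R-2),$$
which completes the induction.

At stage $n$, a point with $d(o,z)<n(R-2)$ is alone in its part. So there are at most $N^n$ such points. For $n=\lceil t/(R-2)\rceil$ we have $N^n\le N^{1+t/(R-2)}\le e^{\sigma+(1-1/\sigma)t}$, because $N\le e^{R-3}$ and $R\le\sigma$.

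\smallskip
(b) Let $D$ be the largest displacement of $o$ by an element of the basis. Let $g\ne1$ and let $p$ lie on a geodesic from $o$ to $go$. The prefixes of $g$ give a chain from $o$ to $go$ in $Fo$ with steps of length at most $D$. Since $(o|go)_p=0$, by (ii) some step $z,z'$ has $(z|z')_p<R$. Hence $d(p,Fo)<R+D$. Dividing the geodesic into pieces of length at most $1$, we write $g$ as a product of at most $2d(o,go)$ elements of the finite set $\{f\in F\mid d(o,fo)\le2R+2D+1\}$. This proves (b).

\smallskip
(c) By Lemma~\ref{lem:axis} there is a point $p$ with
$$d(p,gp)\le\sigma+7,\qquad(g^{-1}p|gp)_p<2 .$$
Define an $F$-invariant graph $\mathcal G$ with vertex set $Fp$ by joining distinct vertices $u,v$ when $(u|v)_w\ge R$ for all $w\in Fp\setminus\{u,v\}$. If $u$ and $v$ are not adjacent, then some third vertex $w$ satisfies $d(u,w)+d(w,v)<d(u,v)+2R$. Both terms on the left are at least $\sigma$, so both are less than $d(u,v)-1000$. By induction on the distance, $\mathcal G$ is connected. We also see that vertices at distance at most $\sigma+1000$ are adjacent. In particular, $p$ is adjacent to $gp$ and to $g^{-1}p$.

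By (ii), every path in $\mathcal G$ from $g^{-1}p$ to $gp$ passes through $p$. Recall that the \emph{blocks} of a graph are the classes of edges under the relation of being equal or lying on a common simple cycle. If $B$ is the block of the edge $\{p,gp\}$, then $g^{-1}B$ is the block of $\{g^{-1}p,p\}$, and we have shown that $g^{-1}B\ne B$.

The incidence graph of the vertices and the blocks of $\mathcal G$ is a tree $\mathcal T$. Since $F$ acts freely on $Fp$, it acts on $\mathcal T$ with trivial edge stabilizers, and the edges $(p,B)$ and $(p,g^{-1}B)$ lie in different orbits. Their images in $\mathcal T/F$ are two distinct edges with the same endpoints. Choose a maximal subtree of $\mathcal T/F$ containing the first one, and lift it to a subtree of $\mathcal T$ containing $(p,B)$. The second edge lies outside the maximal subtree. As $g$ takes $g^{-1}B$ to $B$, we can use $g$ as the stable letter of this edge in the Bass--Serre presentation of $F$ \cite[I.5.4]{Serre}. All edge groups are trivial, so $F=F'*\langle g\rangle$ for some subgroup $F'$. Since $F'$ is free, $g$ is primitive.
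\end{proof}

\section{Congruence covers}\label{sec:congruence}

Let $M$ be a compact arithmetic hyperbolic $3$-manifold and let $M_I\to M$ be its principal congruence covers, defined as in \cite[Section~3]{Bel}. In \cite[Theorem~4.2]{Bel} the bound $\Nfr(M_I)\ge\vol(M_I)^{1/3-o(1)}$ is obtained under arithmetic assumptions which guarantee large homology. These assumptions are no longer needed.

\begin{prop}\label{prop:cong}
There is a constant $c(M)>0$ such that the congruence covers of $M$ satisfy
$$\Nfr(M_I)\ge c(M)\,\vol(M_I)^{1/3}.$$
The same bound holds for $\rk(M_I)$ and for $2\,\sysg(M_I)$.
\end{prop}

\begin{proof}
Katz, Schaps and Vishne \cite[Theorem~1.8]{KSV} proved that the difference $\sys_1(M_I)-\frac23\log\vol(M_I)$ is bounded below by a constant depending only on $M$. It remains to apply Corollary~\ref{cor:mfd}.
\end{proof}

The extension of such results to higher dimensions was left open in \cite[Section~5.1]{Bel}, because the argument there relies on $3$-manifold topology. Corollary~\ref{cor:mfd} removes this obstacle. In any dimension, a family of closed hyperbolic manifolds with $\sys_1(M_i)\ge\kappa\log\vol(M_i)-O(1)$ has $\Nfr(M_i)$ bounded below by a constant multiple of $\vol(M_i)^{\kappa/2}$. For the congruence covers of arithmetic $n$-manifolds of the first type studied by Murillo \cite{Mur}, one can take $\kappa=\frac8{n(n+1)}$.

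\section{Questions and comments about the exponent}\label{sec:questions}

\subsection{}
A closed orientable hyperbolic surface $S$ of genus $g$ has $\Nfr(S)=2g-1$. In this case Corollary~\ref{cor:mfd} says that $\sys_1(S)\le2\log g+C$, which is the classical area bound up to the additive constant. So any improvement of the order of growth in \eqref{eq:intro} would also improve that bound. In the other direction, Buser and Sarnak \cite{BS} constructed surfaces with $\sys_1(S)\ge\frac43\log g-C$. The optimal exponent in Corollary~\ref{cor:mfd} therefore lies in $[\frac12,\frac34]$. This is the interval found in \cite{Bel} for the systolic genus, and we have not been able to narrow it.

\subsection{}
The recent preprint \cite{BM} announces that $\sys_1(S)\le\frac43\log\area(S)$ for all surfaces of large genus, which would give the exponent $\frac34$ for surfaces. However, the Buser--Sarnak examples show that this inequality cannot hold as stated. Take a maximal order in the quaternion algebra over $\Q$ of discriminant $6$. Its group of units of norm one has coarea $2\pi/3$ (see \cite[Chapter~11]{MR}). If $q$ is prime to $6$ and divisible by $35$, the principal congruence surface $S_q$ has
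$$\area(S_q)=\frac\pi3\,q^3\prod_{p\mid q}(1-p^{-2})<0.99\,q^3.$$
A non-trivial element $1+qx$ of norm one has trace $2-q^2\,{\rm nrd}(x)$, and ${\rm nrd}(x)\ne0$. Hence $\sys_1(S_q)\ge2\log(q^2-3)>\frac43\log\area(S_q)$. These examples do not exclude the same inequality with an additive constant.

\subsection{}
The constants in our proof are effective but very poor, and it would be useful to have a version of \eqref{eq:intro} with a reasonable value of $c$. It is also natural to ask whether a displacement logarithmic in $k$ suffices in the theorem of Avramidi and Delzant \cite{AD} that $k$-generated ideals of the group algebra are free. This would give exponential lower bounds for the number of cells of $M$ in every intermediate dimension.

\begin{thebibliography}{BCW}

\bibitem[Ar]{Arzh} G.~N.~Arzhantseva, \emph{A dichotomy for finitely generated subgroups of word hyperbolic groups}, Contemp. Math. \textbf{394} (2006), 1--10.

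\bibitem[AD]{AD} G.~Avramidi and T.~Delzant, \emph{Group rings and hyperbolic geometry}, arXiv:2309.16791.

\bibitem[BCW]{BCW} D.~Bachman, D.~Cooper and M.~E.~White, \emph{Large embedded balls and Heegaard genus in negative curvature}, Algebr. Geom. Topol. \textbf{4} (2004), 31--47.

\bibitem[Be]{Bel} M.~Belolipetsky, \emph{On $2$-systoles of hyperbolic $3$-manifolds}, Geom. Funct. Anal. \textbf{23} (2013), 813--827.

\bibitem[BD]{BD} M.~Belolipetsky and C.~D\'oria, \emph{Free subgroups of $3$-manifold groups}, Groups Geom. Dyn. \textbf{14} (2020), 243--254.

\bibitem[BM]{BM} J.~Benavides Luna and P.~G.~P.~Murillo, \emph{Systole and kissing number of closed hyperbolic surfaces}, arXiv:2611.24824.

\bibitem[BP]{BP} M.~Bourdon and H.~Pajot, \emph{Cohomologie $l_p$ et espaces de Besov}, J. Reine Angew. Math. \textbf{558} (2003), 85--108.

\bibitem[BS]{BS} P.~Buser and P.~Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.

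\bibitem[De]{Del} T.~Delzant, \emph{Sous-groupes \`a deux g\'en\'erateurs des groupes hyperboliques}, Group theory from a geometrical viewpoint (Trieste, 1990), World Scientific, 1991, 177--189.

\bibitem[Fr]{Fr} A.~H.~Frink, \emph{Distance functions and the metrization problem}, Bull. Amer. Math. Soc. \textbf{43} (1937), 133--142.

\bibitem[G1]{Gr1} M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory, MSRI Publ. \textbf{8}, Springer, 1987, 75--263.

\bibitem[G2]{Gr2} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part~1: Homology versus volume in the spaces of cycles}, Geom. Funct. Anal. \textbf{19} (2009), 743--841.

\bibitem[KW]{KW} I.~Kapovich and R.~Weidmann, \emph{Nielsen methods and groups acting on hyperbolic spaces}, Geom. Dedicata \textbf{98} (2003), 95--121.

\bibitem[KSV]{KSV} M.~Katz, M.~Schaps and U.~Vishne, \emph{Logarithmic growth of systole of arithmetic Riemann surfaces along congruence subgroups}, J. Differential Geom. \textbf{76} (2007), 399--422.

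\bibitem[La]{Lang} U.~Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. \textbf{5} (2013), 297--331.

\bibitem[LW]{LW} B.~Liu and S.~Wang, \emph{Discrete subgroups of small critical exponent}, Geom. Topol. \textbf{27} (2023), 2347--2381.

\bibitem[Lo]{Lo} R.~\L ochowski, \emph{On truncated variation of Brownian motion with drift}, Bull. Pol. Acad. Sci. Math. \textbf{56} (2008), 267--281.

\bibitem[Lu]{Luck} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[MR]{MR} C.~Maclachlan and A.~W.~Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Grad. Texts in Math. \textbf{219}, Springer, 2003.

\bibitem[Mu]{Mur} P.~G.~P.~Murillo, \emph{Systole of congruence coverings of arithmetic hyperbolic manifolds}, Groups Geom. Dyn. \textbf{13} (2019), 1083--1102.

\bibitem[NS]{NS} B.~Nica and J.~\v{S}pakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. \textbf{10} (2016), 951--964.

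\bibitem[Pa]{Pat} S.~J.~Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136} (1976), 241--273.

\bibitem[Se]{Serre} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem[Su]{Sul} D.~Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES \textbf{50} (1979), 171--202.

\end{thebibliography}

\end{document}
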